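# Lipschitz calibrations for least gradient problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Moradifam proved that a single bounded measurable divergence-free field $T$ determines the level sets of all minimizers of a least gradient problem. We determine the optimal interior regularity of such a field. For smooth elliptic integrands and arbitrary $L^1$ boundary data, $T$ can be chosen locally Lipschitz outside a closed null set on which every such field is discontinuous. This set is empty for $n\le 3$, and for $n\le 7$ when the integrand is weighted or Riemannian. In the latter case $T\in W^{1,p}_{\rm loc}$ for all $p<8$ in every dimension. All these thresholds are sharp. The proof also shows that on a closed oriented Riemannian manifold of dimension $n\le7$, every cohomology class of degree $n-1$ has a Lipschitz representative of least comass.

## 1. Introduction

### 1.1. The problem

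Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded open set with Lipschitz boundary. Let $\varphi$ be continuous on $\overline\Omega\times\mathbb R^n$, with $\varphi(x,\cdot)$ a norm for each $x\in\Omega$ and $\varphi(x,\xi)\le\alpha|\xi|$. Write $\varphi^0$ for the dual norm. For $f\in L^1(\partial\Omega)$, consider
$$
\min_{w\in BV(\Omega)}\ \int_\Omega\varphi(x,Dw)+\int_{\partial\Omega}\varphi(x,\nu_\Omega)|f-w|\,d\mathcal H^{n-1}. \tag{1}
$$
Every solution of the least gradient problem with trace $f$ is a minimizer of (1) [Mo].

Call a bounded measurable field $Y$ *admissible* if $\operatorname{div}Y=0$ and $\varphi^0(x,Y)\le1$ a.e. Let $(Y,Dw)$ and $[Y,\nu_\Omega]$ be Anzellotti's pairing and normal trace [An]. Let $\mathcal D$ be the set of *dual solutions*, that is, admissible fields maximizing $\int_{\partial\Omega}f\,[Y,\nu_\Omega]$. The main theorem of [Mo] and its proof give the following.

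**Theorem 0** (Moradifam). *The set $\mathcal D$ is nonempty. Every $T\in\mathcal D$ and every minimizer $w$ of (1) satisfy*
$$
(T,Dw)=\varphi(x,Dw)\ \text{ in }\Omega,\qquad [T,\nu_\Omega](f-w)=\varphi(x,\nu_\Omega)|f-w|\ \text{ a.e. on }\partial\Omega. \tag{2}
$$

Here $T$ is only in $L^\infty$. On the jump and Cantor parts of $Dw$, the first identity therefore has to be read through the pairing.

### 1.2. Previous results

Measurable calibrating fields are constructed in various settings by Federer [Fe], Mazón–Rossi–Segura de León [MRS], Mazón [Ma] and Backus [B4]. The best general regularity results I know of are these.

* Chambolle, Goldman and Novaga [CGN] proved that a Lebesgue point of $T$ on a level surface is a regular point of that surface. They proved the converse for $n=2,3$.
* The unit normal of a minimal foliation, or of a minimal lamination with bounded curvature, is Lipschitz (Solomon [So], Backus [B1]). This does not provide an admissible field across the gaps of the lamination.
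* For $n=2$, admissible fields are locally rotated gradients of subsolutions of a Hamilton–Jacobi equation. Continuous and Lipschitz calibrations then come from the scalar theory (Fathi–Siconolfi [FS], Bernard [Be], Evans–Savin [ES]).
* On closed manifolds of dimension at most 7, Bangert and Cui [BC] *assume* that a continuous calibration exists. Backus works with $L^\infty$ forms because continuous ones could not be constructed [B3, §2.2], and considers their existence unlikely in general [B2, §1.2].
* Liu [Li] records Freedman's question about the best regularity of calibrations in codimension one. He shows that discontinuities can be forced when $n\ge8$.

To my knowledge, for $n\ge3$ there was no general existence theorem for a continuous or weakly differentiable $T$, even when $\varphi(x,\xi)=|\xi|$.

### 1.3. New results

Say that $\varphi$ is *smooth and elliptic* on an open set $U$ if it is $C^\infty$ on $U\times(\mathbb R^n\setminus\{0\})$ and $D_\xi^2(\varphi^2)$ is positive definite there. Say that it is *quadratic* if moreover $\varphi(x,\cdot)^2$ is a quadratic form for each $x\in U$. The quadratic class contains the integrands $a(x)|\xi|$ and $a(x)(\sigma_0(x)\xi\cdot\xi)^{1/2}$ of conductivity imaging, for smooth positive $a$ and $\sigma_0$.

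**Theorem 1.** *In the setting of Theorem 0, let $U\subset\Omega$ be any open set on which $\varphi$ is smooth and elliptic. There are a field $T\in\mathcal D$, which therefore satisfies (2) for all minimizers, and relatively closed sets $S\subset A\subset U$ with the following properties.*

**(a)** *$T$ is locally Lipschitz in $U\setminus S$. In $U\setminus A$ it is $C^\infty$ and $\varphi^0(x,T)<1$.*

**(b)** *No $Y\in\mathcal D$ has a Lebesgue point in $S$; in particular $|S|=0$. No $Y\in\mathcal D$ has $\operatorname{ess\,sup}\varphi^0(x,Y)<1$ on a neighborhood of a point of $A$.*

**(c)** *For every minimizer $w$ and every $t\in\mathbb R$, the set $S\cap\partial\{w>t\}$ is exactly the singular set of $\partial\{w>t\}$ in $U$. Moreover $|Dw|(S)=0$, and the continuous representative of $T$ on $U\setminus S$ satisfies*
$$T=\varphi_\xi\Big(x,\frac{Dw}{|Dw|}\Big)\qquad |Dw|\text{-a.e. in }U.$$

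**(d)** *If $n\le3$, or if $n\le7$ and $\varphi$ is quadratic, then $S=\emptyset$ and $T\in W^{1,\infty}_{\rm loc}(U)$.*

**(e)** *If $n\ge8$ and $\varphi$ is quadratic, then $T\in W^{1,p}_{\rm loc}(U)$ for every $p<8$, and $\dim_{\mathcal H}S\le n-8$.*

*The local bounds in (d) and (e) are independent of $f$. In case (d), if $\varphi$ is independent of $x$ and $U=\Omega$, then*
$$|DT(x)|\le \frac{C(n,\varphi)}{\operatorname{dist}(x,\partial\Omega)}. \tag{3}$$

Thus $T$ is Lipschitz near every point at which some dual solution has a Lebesgue point. Section 6 shows that "Lipschitz" cannot be replaced by $C^1$, and that the numbers $3$, $7$, $8$ and $n-8$ are optimal.

**Theorem 2.** *Let $M$ be a closed oriented Riemannian manifold of dimension $n\ge2$. Every class in $H^{n-1}(M;\mathbb R)$ has a representative of least $L^\infty$ norm with the following regularity. If $n\le7$, it is Lipschitz. If $n\ge8$, it lies in $W^{1,p}$ for all $p<8$ and is locally Lipschitz outside a closed set of dimension at most $n-8$.*

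By [Fe], every homologically area-minimizing hypersurface in $M$ has a measurable calibration. For $n\le7$ it therefore has a Lipschitz one.

### 1.4. Method

For $\varphi=|\xi|$, we obtain $T$ locally as a limit of fields $Du/W$, where $W=\sqrt{1+|Du|^2}$ and $u$ solves the minimal surface equation. There is no bound on $Du$. However, the full derivative of $Du/W$ is controlled by the curvature of the graph and the *tangential* gradient of $\log W$. Since $1/W$ is a positive Jacobi field, Harnack's inequality bounds the latter however steep the graph is.

Several ingredients are borrowed. This use of Harnack's inequality is modeled on Solomon [So]. Limits of graphs with infinite values are Miranda's generalized solutions [Gi, Ch. 16]. Section 4 combines the counting argument of Cheeger–Naber [CN] with the rigidity of non-crossing cones used by Chodosh–Mantoulidis–Schulze [CMS]. The set $A$ is the analogue of the Aubry set in [FS, Be] and of the canonical lamination in [B3].

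## 2. Minimizing sets

### 2.1. Known facts

Let $\Psi(X,p)$ be a smooth elliptic norm on an open subset of $\mathbb R^N$. A set $E$ is *minimizing* if it has locally finite perimeter and minimizes $\int\Psi(X,D\chi_E)$ under compactly supported changes. Sets are identified up to null sets, and $\partial E=\operatorname{spt}D\chi_E$. A point of $\partial E$ is *regular* if $\partial E$ is a smooth hypersurface near it. The other points form $\operatorname{sing}\partial E$.

We use the following results. For (G1)–(G3), see [ASS, SS, Gi, S2].

**(G1)** Minimizing sets satisfy uniform local perimeter and density bounds. Suppose $E_j$ is minimizing for $\Psi_j$ and $\Psi_j\to\Psi$ smoothly. Then a subsequence converges in $L^1_{\rm loc}$ to a minimizing set $E$ for $\Psi$. The perimeter measures converge, and $\partial E_j\to\partial E$ locally in the Hausdorff sense.

**(G2)** Near a regular point of $\partial E$, these $\partial E_j$ are eventually smooth graphs converging smoothly to $\partial E$.

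**(G3)** We have $\mathcal H^{N-1}(\operatorname{sing}\partial E)=0$. The singular set is empty if $N\le3$, or if $N\le7$ and $\Psi$ is quadratic.

**(G4)** (Solomon–White [SW].) Let $\Gamma$ be a connected smooth $\Psi$-stationary hypersurface. If the support of a $\Psi$-stationary varifold, such as a minimizing boundary, lies on one side of $\Gamma$ and meets $\Gamma$, then it contains $\Gamma$.

**(G5)** Consider area-minimizing cones, regarded as sets, with vertex $0$ on their boundary. Two nested cones coincide [S3]. The regular part of the boundary of a cone is connected [BG]. If the cone is singular, every positive Jacobi field on the regular part tends to zero at infinity along each regular ray [CMS, Lemma 4.3].

A quadratic $\Psi$ is the area integrand of the Riemannian metric $g$ defined by $\Psi^2=(\det g)\,g^{ij}p_ip_j$. So the monotonicity formula [S2] is available in that case.

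**Lemma 2.1.** *Let $E$ and $G$ be minimizing sets, one contained in the other. If $X\in\partial E$ is a regular point of $\partial G$, then $E=G$ near $X$.*

*Proof.* Since $\Psi$ is even, we may pass to complements and assume $G\subset E$. Work in a small neighborhood of $X$ in which $\Gamma=\partial G$ is a connected smooth graph. By (G4), $\Gamma\subset\partial E$. Hence $E=G$ near every point of $\Gamma\setminus\operatorname{sing}\partial E$.

Put $E'=E\setminus G$. By (G3), $\mathcal H^{N-1}(\partial E'\cap\Gamma)=0$. So $D\chi_G$ and $D\chi_{E'}$ are mutually singular. For any compactly supported modification $H$ of $E'$, the $\Psi$-perimeters therefore satisfy
$$\operatorname{Per}(E')+\operatorname{Per}(G)=\operatorname{Per}(E)\le\operatorname{Per}(H\cup G)\le\operatorname{Per}(H)+\operatorname{Per}(G).$$
Thus $E'$ is minimizing. Its boundary lies on one side of $\Gamma$ and does not contain $\Gamma$, so by (G4) it misses $\Gamma$. Hence $E'$ is null near $X$. ∎

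**Lemma 2.2.** *Let $\mathbf C,\mathbf C'\subset\mathbb R^N$ be area-minimizing cones with vertex $0\in\partial\mathbf C\cap\partial\mathbf C'$, and let $\mathbf C$ be singular. If one of $\mathbf C$ and $\mathbf C'+v$ contains the other, then $v$ belongs to*
$$V(\mathbf C)=\{v:\mathbf C+sv=\mathbf C\text{ for all }s\in\mathbb R\}.$$
*This subspace has dimension at most $N-8$.*

*Proof.* By dilation, the same inclusion holds between $\mathbf C$ and $\mathbf C'+sv$ for all $s>0$. Letting $s\to0$ and using (G5) gives $\mathbf C=\mathbf C'$. So $\chi_{\mathbf C}$ is monotone in the direction $v$, and the Jacobi field $\nu\cdot v$ does not change sign.

By connectedness and the strong maximum principle, $\nu\cdot v$ vanishes everywhere or nowhere on the regular part. It is constant along rays, so (G5) excludes the second case. Hence $D_v\chi_{\mathbf C}=0$. The dimension bound follows by splitting off $V(\mathbf C)$ and applying (G3). ∎

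### 2.2. Calibrated sets

Let $O\subset U$ be open and let $Y$ be admissible in $O$. For $v\in BV_{\rm loc}(O)$ and $0\le\eta\in C_c^\infty(O)$, put
$$d_Y(v;\eta)=\int\eta\,\varphi(x,Dv)+\int v\,Y\cdot D\eta\,dx .$$
This is the integral of $\eta$ against the nonnegative measure $\varphi(x,Dv)-(Y,Dv)$. It is affine in $Y$ and lower semicontinuous in $v$ under $L^1_{\rm loc}$ convergence. Since $\int Y\cdot D\eta=0$, the coarea formula gives
$$d_Y(v;\eta)=\int_{\mathbb R}d_Y(\chi_{\{v>t\}};\eta)\,dt. \tag{4}$$

We say that $Y$ *calibrates* $G$ in $O$ if $d_Y(\chi_G;\eta)=0$ for all such $\eta$. A calibrated set is minimizing, as one sees by taking $\eta=1$ where it differs from a competitor. By submodularity of perimeter, if $Y$ calibrates two sets, it calibrates their union and their intersection.

## 3. An equation of minimal surface type

### 3.1. Extending the integrand

We choose a smooth elliptic norm $\Phi(x,\xi,\tau)$ on $\mathbb R^{n+1}$, for $x\in U$, which is even in $\tau$ and satisfies
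$$\Phi(x,\xi,0)=\varphi(x,\xi),\qquad \Phi(x,0,1)\le\sqrt2 .$$
If $\varphi$ is quadratic, take $\Phi^2=\varphi^2+\tau^2$.

In general, choose a smooth convex function $\kappa$ with $\kappa(s)=|s|$ for $|s|\ge1/3$, and put
$$\mathsf m(a,b)=\frac{a+b}2\Big(1+\kappa\Big(\frac{a-b}{a+b}\Big)\Big),\qquad a,b\ge0,\ a+b>0.$$
This function is smooth, convex, 1-homogeneous and nondecreasing in each variable. It equals $\max(a,b)$ when $a\ge2b$ or $b\ge2a$. Choose a smooth $\delta:U\to(0,1]$ with $2\delta(x)|\xi|^2\le\varphi(x,\xi)^2$, constant if $\varphi$ is independent of $x$. Set
$$\Phi^2=\tau^2+\mathsf m\big(\varphi(x,\xi)^2,\ \delta(x)(|\xi|^2+\tau^2)\big).$$
Near points with $\xi=0\ne\tau$, the function $\mathsf m$ equals its second argument, so $\Phi$ is smooth for $(\xi,\tau)\neq0$. The Hessian of $\Phi^2$ is positive definite because $\mathsf m$ is convex, $\mathsf m_a,\mathsf m_b\ge0$ and $\mathsf m_a+\mathsf m_b>0$.

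We regard $\Phi$ as an integrand on $U\times\mathbb R$, invariant under translations in the direction $e=e_{n+1}$. Put $F(x,\xi)=\Phi(x,\xi,\pm1)$. Evenness and the triangle inequality give
$$\varphi\le F\le\varphi+\sqrt2,\qquad \varphi^0(x,F_\xi)\le1 .$$
Since $F_{\xi\xi}>0$, the image of $F_\xi(x,\cdot)$ is open. Hence in fact
$$\varphi^0(x,F_\xi(x,\xi))<1. \tag{5}$$

In this section and the next, $B\Subset U$ is a ball. A *solution* is a smooth function $u$ on $B$ with
$$\operatorname{div}T_u=0,\qquad T_u:=F_\xi(x,Du). \tag{6}$$
Write $W=\sqrt{1+|Du|^2}$ and $\nu=(Du,-1)/W$. The graph $\Sigma$ of $u$ has area element $d\sigma=W\,dx$ and inverse metric $\gamma^{ij}=\delta_{ij}-u_iu_j/W^2$. Its tangential gradient is $\nabla$ and its second fundamental form is $\mathrm{II}$. The divergence-free field $D_{(\xi,\tau)}\Phi(x,\nu(x))$ calibrates the subgraph of $u$. So the subgraph is minimizing in $B\times\mathbb R$.

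The Hessian of $\Phi$ in $p=(\xi,\tau)$ annihilates $p$, and so do its $x$-derivatives. Homogeneity and ellipticity therefore give the following inequalities of quadratic forms, at $(x,Du)$:
$$c\,\gamma\le WF_{\xi\xi}\le C\gamma,\qquad -C\gamma\le WF_{\xi\xi x_k}\le C\gamma. \tag{7}$$
Also $F_\xi$, $F_{\xi x}$ and $F_{\xi xx}$ are bounded, and convexity gives $F_\xi\cdot Du\ge cW-C$.

### 3.2. Gradient bounds and solvability

The next two lemmas are of classical type (Ladyzhenskaya–Ural'tseva [LU], Simon [S1]). We include proofs for our class of integrands.

**Lemma 3.1.** *Let $u\in C^\infty(\overline B)$ be a solution with $|u|\le M_0$.*

*(i) For each ball $B'\Subset B$, $\sup_{B'}|Du|\le C(\Phi,B,B',M_0)$.*

*(ii) If $|Du|\le M_1$ on $\partial B$, then $\sup_B|Du|\le C(\Phi,B,M_0,M_1)$.*

*Proof.* Multiplying (6) by $u$ and integrating by parts gives $\int_BW\,dx\le C$.

Write $F_{ij}=F_{\xi_i\xi_j}$. Differentiate (6) in $x_k$, multiply by $u_k/W$ and sum. By (7),
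$$
\partial_i(F_{ij}W_j)=\frac{F_{ij}\gamma^{kl}u_{jk}u_{il}}W-\frac{u_k}W\big(F_{\xi_i\xi_jx_k}u_{ij}+F_{\xi_ix_ix_k}\big)\ge c|\mathrm{II}|^2-C .
$$
Put $\omega=\log W$ and $a^{ij}=WF_{ij}$. Test this inequality with $\zeta W$, where $\zeta\ge0$ is Lipschitz and vanishes on $\partial B$:
$$\int\big(a^{ij}\omega_j\zeta_i+\zeta a^{ij}\omega_i\omega_j+c\,\zeta|\mathrm{II}|^2\big)d\sigma\le C\int\zeta\,d\sigma .$$

In case (i), let $k=0$ and let $\eta\in C_c^\infty(B;[0,1])$ equal $1$ on $B'$. In case (ii), let $k=\max_{\partial B}\omega$ and $\eta\equiv1$. Put $z=1+(\omega-k)_+$ and take $\zeta=\eta^2(z^q-1)$ with $q\ge1$. The term containing $D\eta$ is absorbed by $\zeta a^{ij}\omega_i\omega_j$ using Cauchy's inequality. We get
$$\int\eta^2\big(qz^{q-1}|\nabla z|^2+(z^q-1)|\mathrm{II}|^2\big)d\sigma\le C\int(\eta^2+|D\eta|^2)z^q\,d\sigma. \tag{8}$$

Let $\mu=n/(n-1)$. The Michael–Simon inequality [MS] gives $\|\psi\|_{L^\mu(\Sigma)}\le C\int(|\nabla\psi|+|\mathrm{II}||\psi|)\,d\sigma$ for $\psi$ vanishing on the boundary. Apply it to $\psi=\eta^2(z^{q/2}-1)^2$. Using (8), the area bound and $z\ge1$, we obtain
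$$\Big(\int\eta^{2\mu}z^{q\mu}d\sigma\Big)^{1/\mu}\le Cq\int(\eta^2+|D\eta|^2)z^q\,d\sigma .$$
By Moser iteration, it remains to bound $I=\int\eta^4(z-1)^2d\sigma$ for a fixed $\eta$.

Test (6) with $u\eta^4(z-1)^2$. Since $(z-1)^2\le W$ and $|Dz|\le W|\nabla z|$, this gives
$$I\le C+C\int\eta^4(z-1)|\nabla z|\,d\sigma,\qquad\text{hence}\qquad I\le C+C\int\eta^4|\nabla z|^2d\sigma .$$
By (8) with $q=1$ and $\eta^2$ in place of $\eta$, the last integral is at most $C\int\eta^2z\,d\sigma\le C+C\sqrt I$. Thus $I\le C$. ∎

**Lemma 3.2.** *Let $x_0\in U$ and let $B=B_r(x_0)$ be sufficiently small, depending only on $\Phi$ and $x_0$. For each $\psi\in C^\infty(\overline B)$ there is a solution $u\in C^\infty(\overline B)$ with $u=\psi$ on $\partial B$. If $\Phi$ is independent of $x$, no smallness is needed.*

*Proof.* For $s\in[0,1]$ put $b^\pm=s\psi\pm K(r^2-|x-x_0|^2)$. For large $K$ we have $\pm D^2b^\pm\le-K\,\mathrm{Id}$ and $\sqrt{1+|Db^\pm|^2}\le3Kr$. Since $n\ge2$, (7) gives $\operatorname{tr}F_{\xi\xi}\ge c/W$. Hence
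$$\pm\operatorname{div}F_\xi(x,Db^\pm)\le-\frac c{3r}+\sup|F_{\xi_ix_i}|<0$$
when $r$ is small, or when $F$ is independent of $x$.

By comparison, a solution with boundary values $s\psi$ lies between $b^-$ and $b^+$. This bounds $|u|$ on $B$ and $|Du|$ on $\partial B$. Lemma 3.1(ii) then bounds $|Du|$ on $B$. The global $C^{1,\beta}$ and Schauder estimates [GT, Theorems 13.2 and 6.6] give a $C^{2,\beta}(\overline B)$ bound independent of $s$.

The linearized operator $\partial_i(F_{ij}\partial_j\,\cdot)$ with Dirichlet conditions is invertible. The function $u=0$ solves the problem for $s=0$, because $F_\xi(x,0)=0$. The method of continuity and elliptic regularity finish the proof. ∎

### 3.3. The key estimate

For a solution $u$ and $x\in B$, define the *regularity scale* $\rho_u(x)>0$ as follows. It is the supremum of those $r\le1$ for which $\Sigma$ contains the graph of a function $h$ over the disc of radius $r$ in the tangent plane at $(x,u(x))$, with
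$$h(0)=0,\qquad Dh(0)=0,\qquad |D^2h|\le1/r.$$

**Lemma 3.3.** *Every solution satisfies $|DT_u(x)|\le C(\Phi,B)/\rho_u(x)$.*

*Proof.* Regard $\nu$ as a field on $B\times\mathbb R$ with $D_e\nu=0$. Its tangential derivatives along $\Sigma$ are bounded by $|\mathrm{II}|$. To find its normal derivative, decompose $e=e^\top+(e\cdot\nu)\nu$. Symmetry of the shape operator gives $D_{e^\top}\nu=\nabla(e\cdot\nu)$. Thus
$$0=\nabla(e\cdot\nu)+(e\cdot\nu)D_\nu\nu.$$
Since $e\cdot\nu=-1/W$, this says that $D_\nu\nu=\nabla\log W$. As $T_u=\Phi_\xi(x,\nu)$, we conclude that
$$|DT_u|\le C\big(1+|\mathrm{II}|+|\nabla\log W|\big). \tag{9}$$

Let $r$ and $h$ be as in the definition of $\rho_u(x)$, so that $|Dh|\le1$. In the rotated coordinates, stationarity of $\Sigma$ reads
$$\mathsf a^{ij}(y,h,Dh)h_{ij}+\mathsf b(y,h,Dh)=0 .$$
The ellipticity constants and the $C^1$ bounds of $\mathsf a$ and $\mathsf b$ depend only on $\Phi$ and $B$.

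Write $e=(e',e'')$ in these coordinates. The translates $h(y-se')+se''$ solve the same equation. Differentiating at $s=0$ shows that $v=e''-e'\cdot Dh$ solves
$$\mathsf a^{ij}v_{ij}+b^kv_k+b^0v=0,$$
where $|b^k|$, $|b^0|$ and the Lipschitz constant of $y\mapsto\mathsf a^{ij}(y,h,Dh)$ are at most $C/r$. Moreover,
$$|v|=\sqrt{1+|Dh|^2}\,/\,W>0.$$

Rescale to the unit disc. Harnack's inequality and the interior gradient estimate [GT, Theorems 8.20 and 8.32] give $|Dv(0)|\le C|v(0)|/r$. Since $Dh(0)=0$, this says that $|\nabla\log W|\le C/r$ at $(x,u(x))$. Insert this in (9). ∎

### 3.4. Limits of solutions

**Lemma 3.4.** *Let $u_j$ be solutions in $B$, and let $x_j\to x_0\in B$ with $u_j(x_j)=0$. Along a subsequence, the subgraphs converge in $L^1_{\rm loc}$ to the subgraph of a function $u:B\to[-\infty,\infty]$. The sets*
$$P=\{u=+\infty\},\qquad Q=\{u>-\infty\}$$
*are minimizing for $\varphi$ in $B$. Along this subsequence:*

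*(i) If $x_0\notin\partial P\cup\partial Q$, then $u_j\to u$ smoothly near $x_0$.*

*(ii) If $x_0\notin\operatorname{sing}\partial P\cup\operatorname{sing}\partial Q$, then $\sup_j|DT_{u_j}(x_j)|<\infty$.*

*Proof.* By (G1), a subsequence of the subgraphs $E_j$ converges to a minimizing set $E$ with $X_0=(x_0,0)\in\partial E$. The function $\chi_E$ is nonincreasing in the direction $e$, so $E$ is the subgraph of some $u$. We have
$$P\times\mathbb R\subset E\subset Q\times\mathbb R .$$
The translates $E-se$ converge to $P\times\mathbb R$ as $s\to+\infty$, and to $Q\times\mathbb R$ as $s\to-\infty$. So both cylinders are minimizing.

Their cross-sections are then minimizing for $\varphi$. Indeed, a better cross-section inserted over an interval of length $L$ would save an amount proportional to $L$, at a cost independent of $L$ at the two ends.

(i) Since $X_0\in\partial E$, the set $P$ must be null and $Q$ must have full measure in a neighborhood of a small closed ball $\overline{B'}$ about $x_0$. Apply (G1) to the translates. It gives an $s>0$ such that $E$ is null near $\overline{B'}\times\{s\}$ and has full measure near $\overline{B'}\times\{-s\}$.

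By (G1) again, the same holds for $E_j$ when $j$ is large. Thus $|u_j|\le s$ on $B'$. Lemma 3.1(i) and interior elliptic regularity give smooth convergence near $x_0$.

(ii) By (i), we may assume that $x_0$ is a regular point of $\partial P$ or of $\partial Q$. By Lemma 2.1, $E$ agrees near $X_0$ with the corresponding cylinder. So $X_0$ is a regular point of $\partial E$. By (G2), $\liminf\rho_{u_j}(x_j)>0$. Apply Lemma 3.3. ∎

## 4. Estimates independent of the solution

**Proposition 4.1.** *Let $B'\Subset B$ be a ball. The following bounds hold for all solutions $u$ in $B$.*

*(i) If $n\le3$, or if $n\le7$ and $\Phi$ is quadratic, then $\sup_{B'}|DT_u|\le C(\Phi,B,B')$.*

*(ii) If $n\ge8$, $\Phi$ is quadratic and $1\le p<8$, then $\int_{B'}|DT_u|^p\,dx\le C(\Phi,B,B',p)$.*

*Proof.* (i) Otherwise there are solutions $u_j$ and points $x_j\to x_0\in\overline{B'}$ with $|DT_{u_j}(x_j)|\to\infty$. Subtract $u_j(x_j)$ from $u_j$ and apply Lemma 3.4. By (G3), $\partial P$ and $\partial Q$ have no singular points. This contradicts Lemma 3.4(ii).

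(ii) Let $g$ be the metric on $U\times\mathbb R$ with area integrand $\Phi$. It is invariant under vertical translations. By the monotonicity formula and the perimeter bound, there are $s_0\in(0,1)$, $\Lambda$ and $\Theta$, independent of $u$, such that for $x\in B'$
$$\theta(x,s)=\exp(\Lambda s)\,s^{-n}\operatorname{Area}_g\big(\Sigma\cap B^g_s(x,u(x))\big)$$
is nondecreasing in $s\in(0,s_0]$ and bounded by $\Theta$.

Fix $\lambda\in(0,1/2)$ and put $s_i=\lambda^is_0$. Given an integer $\ell\ge1$, call $x\in B'$ *$i$-good* if
$$i\ge\ell,\qquad \rho_u(x)\le s_{i+\ell},\qquad \theta(x,s_{i-\ell})-\theta(x,s_{i+\ell})\le1/\ell .$$

**Claim.** *There is an $\ell$, independent of $u$, with the following property. For each $i$-good point $x$ there is an $(n-8)$-dimensional subspace $\Pi\subset\mathbb R^n$ such that every $i$-good point $y$ with $|y-x|\le2s_i$ lies within $\lambda s_i$ of $x+\Pi$.*

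Suppose not. For each $\ell=k$, choose a counterexample $u_k,i_k,x_k$. Let $E_k$ be the subgraph of $u_k$ and put $r_k=s_{i_k}$, so that $r_k\to0$. Along a subsequence, $x_k\to x_\infty$ and
$$G_k=r_k^{-1}\big(E_k-(x_k,u_k(x_k))\big)\to\mathbf C,$$
where $\mathbf C$ is minimizing for the constant metric $g(x_\infty)$ and $0\in\partial\mathbf C$.

The condition on $\theta$ makes the density ratios of $\mathbf C$ about $0$ constant. So $\mathbf C$ is a cone. It is singular by (G2), because $\rho_{u_k}(x_k)/r_k\to0$.

As a limit of subgraphs, $\mathbf C\subset\mathbf C+e$. Lemma 2.2, which applies to any constant metric, gives $e\in V(\mathbf C)$. Hence $V(\mathbf C)\cap(\mathbb R^n\times\{0\})$ has dimension at most $(n+1)-8-1=n-8$. Choose an $(n-8)$-dimensional subspace $\Pi\subset\mathbb R^n$ containing it.

Since the claim fails for this $\Pi$, there are $i_k$-good points $y_k$ such that, along a subsequence,
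$$z_k=(y_k-x_k)/r_k\to z,\qquad \operatorname{dist}(z,\Pi)\ge\lambda.$$
As before, the sets $G'_k=r_k^{-1}(E_k-(y_k,u_k(y_k)))$ subconverge to a minimizing cone $\mathbf C'$ for the same constant metric.

The set $G_k'+(z_k,0)$ is a vertical translate of the subgraph $G_k$, so one of the two contains the other. The same is then true of $\mathbf C'+(z,0)$ and $\mathbf C$. Lemma 2.2 gives $z\in\Pi$. This contradiction proves the claim.

We now estimate the measure of $Z_m=\{x\in B':\rho_u(x)\le s_m\}$. For every $x$, telescoping gives
$$\sum_{i\ge\ell}\big(\theta(x,s_{i-\ell})-\theta(x,s_{i+\ell})\big)\le2\ell\Theta .$$
So a point of $Z_m$ fails to be $i$-good for at most $K=2\ell+2\ell^2\Theta$ indices $i\in\{0,\dots,m-1\}$. Sort the points of $Z_m$ by their set of failing indices. There are at most $(m+1)^K$ classes.

Cover each class successively by balls of radii $s_0,s_1,\dots,s_m$. If $i$ is a good index for the class, the claim shows that the part of the class in one ball of radius $s_i$ is covered by $C_n\lambda^{8-n}$ balls of radius $s_{i+1}$. For the other indices, $C_n\lambda^{-n}$ balls suffice. Here $C_n$ depends only on $n$. Therefore, in outer measure,
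$$|Z_m|\le C\lambda^{-8K}(m+1)^K(C_n\lambda^8)^m .$$

Given $p<8$, choose $\lambda$ at the outset so that $C_n\lambda^{8-p}<1$. Lemma 3.3 then gives
$$\int_{B'}|DT_u|^p\,dx\le C+C\sum_{m\ge0}s_{m+1}^{-p}|Z_m|\le C .\qquad ∎$$

## 5. Proofs of the theorems

### Proof of Theorem 1

**Step 1. The sets $A$ and $S$.** The set $\mathcal D$ is convex, bounded in $L^\infty$ and closed in $L^1$. Choose a sequence $Y_k$ that is $L^1$-dense in $\mathcal D$, and put
$$T_0=\sum_{k\ge1}2^{-k}Y_k\in\mathcal D.$$
Then $d_{T_0}=\sum2^{-k}d_{Y_k}$, and every term is nonnegative. So a set calibrated by $T_0$ in an open set $O\subset U$ is calibrated there by every $Y_k$. By density, it is calibrated by every $Y\in\mathcal D$. From now on we call such a set simply *calibrated*.

Taking unions over all open $O\subset U$ and all sets $G$ calibrated in $O$, define
$$A=\bigcup\,(O\cap\partial G),\qquad S=\bigcup\,(O\cap\operatorname{sing}\partial G).$$

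**Step 2. Construction of $T$.** For Lipschitz functions $v$ on $\mathbb R^n$, put
$$J(v)=\int_U\big(F(x,Dv)-T_0\cdot Dv\big)\,dx\ \in[0,\infty).$$
Let $v_j$ be a minimizing sequence. By mollification we may take $v_j$ smooth. Along a subsequence, $F_\xi(x,Dv_j)$ converges weakly-$*$ in $L^\infty(U)$ to a field $T$. By convexity, $\varphi^0(x,T)\le1$ a.e. Set $T=T_0$ on $\Omega\setminus U$.

The function $L(x)=\sup_\xi|F_{\xi\xi}(x,\xi)|$ is locally bounded in $U$, and $|F_\xi|\le\alpha$. For $\zeta\in C_c^\infty(\mathbb R^n)$ and $s>0$,
$$
\frac{\inf J-J(v_j)}s\le\frac{J(v_j+s\zeta)-J(v_j)}s
\le\int_U(F_\xi(x,Dv_j)-T_0)\cdot D\zeta+\int_U|D\zeta|\min\{2\alpha,sL|D\zeta|\}.
$$
Let $j\to\infty$ and then $s\to0$. Applying the result to $\pm\zeta$ gives $\int_\Omega(T-T_0)\cdot D\zeta=0$. Hence $\operatorname{div}T=0$ and $[T,\nu_\Omega]=[T_0,\nu_\Omega]$. Thus $T\in\mathcal D$.

**Step 3. Local approximation by solutions.** Fix $x_0\in U$ and a ball $B\Subset U$ centered at $x_0$ as in Lemma 3.2. Let $u_j$ be the solution in $B$ with boundary values $v_j$. Extend it by $v_j$ outside $B$, which gives a Lipschitz function on $\mathbb R^n$.

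A convex function $H$ on $\mathbb R^n$ with $L_0$-Lipschitz gradient satisfies
$$H(b)-H(a)-DH(a)\cdot(b-a)\ge\frac{|DH(b)-DH(a)|^2}{2L_0}.$$
Both $T_0$ and $T_{u_j}$ are divergence free in $B$, and $v_j-u_j$ vanishes on $\partial B$. Therefore
$$
\begin{aligned}
J(v_j)-J(u_j)&=\int_B\big(F(x,Dv_j)-F(x,Du_j)-T_{u_j}\cdot D(v_j-u_j)\big)\\
&\ge c\int_B|F_\xi(x,Dv_j)-T_{u_j}|^2 .
\end{aligned}
$$
The left side is at most $J(v_j)-\inf J$, which tends to $0$. It follows that
$$T_{u_j}\overset{*}{\rightharpoonup}T\ \text{ in }B,\qquad \int_B\big(\varphi(x,Du_j)-T_0\cdot Du_j\big)\le J(u_j)\le C. \tag{10}$$

**Step 4. Regularity of $T$.** Take any subsequence of $(u_j)$ and any points $x_j\to x_0$. Apply Lemma 3.4 to $u_j-u_j(x_j)$, obtaining $u$, $P$ and $Q$. We show that $P$ and $Q$ are calibrated in $B$.

After passing to a further subsequence, $\{u_j-u_j(x_j)>t\}\to\{u>t\}$ in $L^1(B)$ for a.e. $t$. Fix $0\le\eta\in C_c^\infty(B)$. By (4), (10), lower semicontinuity and Fatou's lemma,
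$$\int_{\mathbb R}d_{T_0}(\chi_{\{u>t\}};\eta)\,dt\le C\sup\eta .$$
So the integrand tends to zero along some sequence $t\to+\infty$ and along some sequence $t\to-\infty$. Along these sequences $\{u>t\}$ converges to $P$ and to $Q$, respectively. Lower semicontinuity gives
$$d_{T_0}(\chi_P;\eta)=d_{T_0}(\chi_Q;\eta)=0.$$

Suppose $x_0\notin A$, and take $x_j=x_0$. Then Lemma 3.4(i) applies, so $T=T_u$ near $x_0$ with $u$ smooth. By (5), $\varphi^0(x,T)<1$ there.

Suppose $x_0\notin S$. We claim that $|DT_{u_j}|$ is bounded on some neighborhood of $x_0$, uniformly for large $j$. Otherwise there would be a subsequence and points $x_j\to x_0$ with $|DT_{u_j}(x_j)|\to\infty$. The corresponding sets $P$ and $Q$ are calibrated, so $x_0$ is not a singular point of either boundary. This contradicts Lemma 3.4(ii). By (10), $T$ is Lipschitz near $x_0$.

**Step 5. Optimality and closedness.** Let $Y\in\mathcal D$, and let $G$ be calibrated near a point $x_0\in\partial G$.

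Suppose $\varphi^0(x,Y)\le\vartheta$ near $x_0$ for some $\vartheta\in(0,1)$. Then $Y/\vartheta$ is admissible there. For $\eta$ supported near $x_0$, this gives
$$0=d_Y(\chi_G;\eta)\ge(1-\vartheta)\int\eta\,\varphi(x,D\chi_G),$$
contradicting $x_0\in\partial G$.

For the statement on Lebesgue points we follow [CGN, Theorem 3.7]. Suppose $Y(x_0+r_k\,\cdot)$ converges in $L^1(B_1)$ to a constant $\bar Y$ for some $r_k\to0$. This holds in particular at a Lebesgue point. By (G1), the sets $(G-x_0)/r_k$ subconverge to a set $G_\infty$ with $0\in\partial G_\infty$. By lower semicontinuity, $\bar Y$ calibrates $G_\infty$ in $B_1$ for the integrand $\varphi(x_0,\cdot)$.

The inner normal of $G_\infty$ therefore satisfies $\bar Y\cdot\nu=\varphi(x_0,\nu)$ almost everywhere on the reduced boundary. By ellipticity, at most one unit vector satisfies this. So $G_\infty$ is a half-space in $B_1$, and $x_0$ is a regular point of $\partial G$ by (G2). This proves (b), with $|S|=0$ following from Lebesgue's differentiation theorem.

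Combining (b) for $Y=T$ with Step 4 shows that $U\setminus S$ and $U\setminus A$ are open. This completes (a).

**Step 6. Minimizers.** Let $w$ minimize (1). By (2) and (4), $G=\{w>t\}$ is calibrated in $U$ for a.e. $t$. Approximating $t$ from above and using lower semicontinuity extends this to every $t$. Hence $U\cap\operatorname{sing}\partial G\subset S$.

Conversely, let $x_0\in U$ be a regular point of $\partial G$, and let $P$ be any set calibrated near $x_0$. The sets $P\cap G$ and $P\cup G$ are calibrated, hence minimizing. By Lemma 2.1, near $x_0$ the first is either $G$ or null, and the second is either $G$ or of full measure. Since
$$\chi_P=\chi_{P\cap G}+\chi_{P\cup G}-\chi_G,$$
the function $\chi_P$ equals $\chi_G$, $1-\chi_G$, $0$ or $1$ near $x_0$. In no case is $x_0$ a singular point of $\partial P$. So $x_0\notin S$.

The coarea formula and (G3) now give $|Dw|(S)=0$. On $U\setminus S$ the field $T$ is locally Lipschitz, so $(T,Dw)=T\cdot Dw$ there. With $\nu_w=Dw/|Dw|$, identity (2) becomes $T\cdot\nu_w=\varphi(x,\nu_w)$ at $|Dw|$-a.e. point. Since $\varphi^0(x,T)\le1$ everywhere in $U\setminus S$, this means $T=\varphi_\xi(x,\nu_w)$. This proves (c).

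**Step 7. Uniform estimates.** The derivative bounds in (d) and (e) follow from (10) and Proposition 4.1. The balls and the constants depend on $\Phi$ but not on $f$. In case (d), $S=\emptyset$ by (G3).

In case (e), for $1<p<8$ the non-Lebesgue points of a $W^{1,p}_{\rm loc}$ function form a set of dimension at most $n-p$ [EG, §§4.7–4.8]. By (b), letting $p\uparrow8$ gives $\dim_{\mathcal H}S\le n-8$.

Finally, if $\varphi$ is independent of $x$, every ball $B\Subset\Omega$ is allowed in Step 3. Equation (6) is then invariant under $u\mapsto r^{-1}u(x_0+r\,\cdot)$. Scaling Proposition 4.1(i) gives (3). ∎

### Proof of Theorem 2

The zero class is trivial, so normalize the least $L^\infty$ norm in the class to be $1$. Identify closed $(n-1)$-forms with divergence-free fields through $Y\mapsto\iota_Y\mathrm{vol}$. Let $\mathcal D$ be the set of fields in the class with $|Y|\le1$. It is convex and closed in $L^1$, and it is nonempty by weak-$*$ compactness. Choose $T_0$ as in Step 1.

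In Step 2, minimize instead
$$J(\beta)=\int_M\big(\sqrt{1+|\beta|^2}-\beta(T_0)\big)\,d\mathrm{vol}\ge0$$
over closed $L^\infty$ one-forms $\beta$. Each such form is a smooth closed form plus the differential of a Lipschitz function. So there is a smooth minimizing sequence $\beta_j$.

Let $T$ be a weak-$*$ limit of $\beta_j^\sharp/\sqrt{1+|\beta_j|^2}$. The variation in Step 2 gives $\int_M\beta(T-T_0)\,d\mathrm{vol}=0$ for every smooth closed $\beta$. Hence $\operatorname{div}T=0$, and $T\in\mathcal D$ by Poincaré duality.

Steps 3, 4, 5 and 7 are local. In a coordinate ball, write $\beta_j=dv_j$, multiply all fields by $\sqrt{\det g}$, and use the quadratic integrands
$$\varphi=\sqrt{\det g}\;|\xi|_g,\qquad \Phi=\sqrt{\det g}\;(|\xi|_g^2+\tau^2)^{1/2}.$$
The normalization $\Phi(x,0,1)\le\sqrt2$ was needed only to make $J$ finite. So these steps apply unchanged. ∎

## 6. Sharpness

We use the following observation. Suppose $w$ is Lipschitz, $Y$ is admissible and $Y\cdot Dw=\varphi(x,Dw)$ a.e. Then $w$ minimizes (1) with $f=w|_{\partial\Omega}$. If also $\varphi(x,\cdot)$ is differentiable at $Dw(x)$ for a.e. $x$, then (2) forces $\mathcal D=\{Y\}$.

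Unless stated otherwise, $\Omega$ is the unit ball.

**Lipschitz cannot be improved to $C^1$.** Let $\varphi=|\xi|$ and $n\ge2$. Put $w=x_2$ for $x_2\le0$ and $w=\arctan\frac{x_2}{x_1+2}$ for $x_2>0$. The field $Y=Dw/|Dw|$ equals $e_2$ for $x_2<0$ and
$$\frac{(-x_2,\ x_1+2,\ 0,\dots,0)}{\sqrt{(x_1+2)^2+x_2^2}}\qquad\text{for }x_2>0 .$$
It is Lipschitz and divergence free, so it is the only dual solution. It is not differentiable on $\{x_2=0\}$.

**The numbers $7$, $8$ and $n-8$.** Let $\varphi=|\xi|$, $n\ge8$ and
$$E=\{(y,y',y'')\in\mathbb R^4\times\mathbb R^4\times\mathbb R^{n-8}:|y|<|y'|\}.$$
This set is minimizing [BDG]. By the coarea formula, $\chi_E$ minimizes (1) with its own trace. By Theorem 1(b) and (c), every dual solution is discontinuous at every point of the $(n-8)$-dimensional set $Z=\Omega\cap\{y=y'=0\}$.

Suppose some $Y\in\mathcal D$ belonged to $W^{1,8}_{\rm loc}$. Then $r^{8-n}\int_{B_r(x)}|DY|^8\to0$ for $\mathcal H^{n-8}$-a.e. $x$ [EG, §2.4.3], hence for some $x\in Z$. By Poincaré's inequality, a sequence of blow-ups of $Y$ at $x$ would converge to a constant. Step 5 excludes this.

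**The number $3$.** The cone $\{|y|<|y'|\}\subset\mathbb R^2\times\mathbb R^2$ is minimizing for a smooth elliptic norm (Morgan [Mg]; see also [MY]). For that norm and the trace of this cone, Theorem 1(b) and (c) show that no dual solution is continuous at $0$.

**A regularity hypothesis on $\varphi$ is necessary.** Let $n=2$. For $\varphi=|\xi_1|+|\xi_2|$ and $w=x_2(2+x_1)$, the only dual solution is the discontinuous field $(\operatorname{sign}x_2,1)$.

Continuity in $x$ is also insufficient, even when $\varphi^2$ is a quadratic form. On $\Omega=B_{1/2}\subset\mathbb C$, consider the area-preserving bi-Lipschitz map
$$H(x)=x\exp\big(i\log\log(1/|x|)\big).$$
As $x\to0$ we have $DH=R(x)(\mathrm{Id}+o(1))$, where $R(x)$ is the rotation through the angle $\log\log(1/|x|)$. Hence $\varphi(x,\xi)=|DH(x)^{-\mathsf T}\xi|$ extends continuously to $x=0$. For $w=\operatorname{Re}H$, the only dual solution is
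$$Y=DH^{-1}e_1=(\partial_2\operatorname{Im}H,\,-\partial_1\operatorname{Im}H),$$
which has no limit at $0$.
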